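\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\stX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ra}{\rightarrow}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Nonexistence of smooth coverings]
{Nonexistence of smooth coverings for complete varieties and stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}


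\begin{abstract}
Over any algebraically closed field and in each dimension at least three,
we construct a smooth complete rational variety whose only finite
coverings by smooth varieties are the identity and, in positive
characteristic, the powers of Frobenius. The same holds for coverings with
log canonical singularities. It follows that the covering theorems of
Bloch--Gieseker and Kresch--Vistoli are false without quasiprojectivity:
there are smooth proper gerbes, orbifolds and algebraic spaces that
receive no finite surjective morphism from a smooth scheme.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $\stX$ be a smooth separated Deligne--Mumford stack of finite type over
a field. Is there a finite surjective morphism $Y\ra\stX$ from a
\emph{smooth scheme}?
Coverings of this kind are in constant use. In \textit{intersection theory},
they reduce computations on moduli spaces to computations on smooth
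varieties. In the study of \textit{positivity}, one extracts roots of
invertible sheaves on Bloch--Gieseker coverings (\cite{BG}, Lemma 2.1); here
$\stX$ is a gerbe of roots. In the proofs of \textit{vanishing theorems},
one extracts roots of divisors on Kawamata coverings
(\cite{Kawamata}, Theorem 17); here $\stX$ is a root stack.

A finite covering by some scheme always exists (\cite{EHKV}, Theorem 2.7),
but there is no control over its singularities, and resolving them destroys
finiteness. The best general result is due to Kresch and Vistoli
(\cite{KV}, Theorem 2.1): a smooth covering exists if $\stX$ is a quotient
stack and its coarse moduli space is \emph{quasiprojective}. All these
constructions of smooth coverings rest on Bertini's Theorem. To our knowledge
it has remained open whether quasiprojectivity is really needed, even for
gerbes of roots over smooth complete varieties, or for algebraic spaces.

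We show that it is needed, in every characteristic. In each dimension
$n\geq 3$ we construct a smooth complete rational variety $X$ (Theorem
\ref{construction}). The main result (Theorem \ref{main}) says that every
finite surjective morphism onto $X$ from a smooth variety, or merely a log
canonical one, is an isomorphism or a power of Frobenius. In characteristic
zero, then, $X$ has no smooth branched coverings whatsoever.
From this we deduce that some invertible sheaf on $X$ acquires no root of
order prime to the characteristic on any smooth covering
(Proposition \ref{roots}), and that a complete variety with a
single cyclic quotient singularity need not be the finite image of a smooth
variety (Proposition \ref{singular}). The answer to the opening question
is therefore negative, for gerbes, for orbifolds, and for algebraic spaces
(Theorem \ref{stacks}). The bound $n\geq 3$ is optimal
(Remark \ref{surfaces}).

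The construction of $X$ borrows two known ideas. One is Hironaka's method of
gluing different modifications of a projective variety
(\cite{Hartshorne}, Appendix B, Example 3.4.1). The other is the cyclic
arrangement of cones with which Payne \cite{Payne} and Fujino and Payne
\cite{FP} produced smooth complete toric threefolds without nontrivial nef
line bundles, by adding up convexity inequalities around a cycle. We use a
quantitative form of their argument, applied to a convex function that
measures the ramification of a covering. The properties of this function
come from intersection theory on normal surfaces. Toric varieties themselves
always have smooth coverings, namely the power maps, so we have to play
many torus structures against each other.

\section{Construction of the varieties}

We fix an algebraically closed ground field $k$ and an integer $n\geq 3$.
A \emph{variety} is an integral separated $k$-scheme of finite type.
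Let $K$ be the function field of $\AA^n$. In this section we single out
finitely many 2-dimensional regular local rings in $K$, and show that they
fit into one smooth complete variety.

By a \emph{coordinate system} we mean a tuple $x=(x_1,\ldots,x_n)$ of
polynomials of degree one that generate the coordinate ring of $\AA^n$.
It determines a torus $T=\Spec k[x_1^{\pm1},\ldots,x_n^{\pm1}]$, and each
primitive vector $\rho\in\ZZ^n$ determines a monomial valuation $v_\rho$ of
$K$, with $v_\rho(x^m)=\langle m,\rho\rangle$.
Let $\eps_1,\ldots,\eps_n$ be the standard basis of $\ZZ^n$, with indices
read modulo $n$. Set $N=10n$ and
\begin{equation}
\label{vectors}
\rho_i=N\eps_{i-1}+3N\eps_i+\sum_{l\neq i-1,i}\eps_l,\qquad
\rho_i'=(N+1)\eps_{i-1}-3N\eps_i+\sum_{l\neq i-1,i}\eps_l.
\end{equation}
The minor of these two vectors in the positions $i-1$ and $i+1$ equals $-1$.
So they generate a regular 2-dimensional cone $\tau_i$. Let
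$R_i(x)\subset K$ be the local ring of the affine toric variety of $\tau_i$
at the generic point of its closed orbit. It is regular of dimension two.

We shall use $12n^2$ coordinate systems. Choose linear forms $z_{hi}$ on
$\AA^n$ and points $o_{hj}\in\AA^n(k)$, where $1\leq h,i\leq n$ and
$1\leq j\leq 12n$, and set
$$
x^{hj}=(z_{h1}-z_{h1}(o_{hj}),\ldots,z_{hn}-z_{hn}(o_{hj})).
$$
Since $n\geq 3$, a general choice has the following properties:
\begin{enumerate}
\item Any $n$ of the $n^2$ forms $z_{hi}$ are linearly independent. In
particular, each $x^{hj}$ is a coordinate system.
\item For fixed $h$ and $i$, the $12n$ values $z_{hi}(o_{hj})$ are pairwise
different.
\item Coordinate axes of two systems with different $h$ are not parallel.
\item Coordinate axes of two different systems do not meet in $\AA^n$.
\end{enumerate}
We fix such a choice and call the $R_i(x^{hj})$ the \emph{marked rings}.

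\begin{theorem}
\label{construction}
There is a smooth complete variety $X$ with function field $K$ such that each
marked ring is the local ring of a point of $X$. It contains the
complement $V$ of finitely many lines in $\PP^n$ as an open subset.
\end{theorem}

We call these points of $X$ the \emph{marked points}.
The proof starts with a check on the cones.

\begin{proposition}
\label{disjoint}
For $i\neq j$ we have $\tau_i\cap\tau_j=\{0\}$.
\end{proposition}

\proof
A nonzero $u\in\tau_i$ satisfies $u_{i-1}>0$, and $|u_l|\leq 3u_{i-1}$ for
all $l$, and $u_l\leq u_{i-1}/N$ for $l\neq i-1,i$. As $n\geq 3$, we cannot
have both $j-1=i$ and $i-1=j$. By symmetry, assume $j-1\neq i$. If $u$ were
also in $\tau_j$, we would get
$0<u_{j-1}\leq u_{i-1}/N\leq 3u_{j-1}/N$, which is absurd.
\qed

\medskip
\emph{Proof of Theorem \ref{construction}:}
The axes of our coordinate systems meet the hyperplane at infinity in
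$n^2$ points. Let $P\ra\PP^n$ be the blowing-up of these points. For
$s=(h,j)$, let $\Gamma_s\subset P$ be the union of the strict transforms of
the $n$ axes of $x^s$. Distinct parallel lines are separated in $P$, so by
(iv) the complete curves $\Gamma_s$ are pairwise disjoint.

Fix $s$, and let $P_s\ra\PP^n$ be the blowing-up of only those $n$ points
that lie on the axes of $x^s$. By (iii), the map $P\ra P_s$ is an isomorphism
near $\Gamma_s$. The variety $P_s$ is toric for the torus of $x^s$.
The strict transform of the $i$-th axis consists of three orbits. Their cones
are generated by the $\eps_l$ with $l\neq i$, either alone, or together with
$\eps_i$, or together with $-\eps_i$. The union of the relative interiors
of these three cones is
$$
\{u\in\RR^n\mid u_l>0\text{ for all } l\neq i\},
$$
and this set contains $\tau_i-\{0\}$. Hence $\tau_i$ meets the cones in the
fan of $P_s-\Gamma_s$ only at the origin. By Proposition \ref{disjoint},
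adding $\tau_1,\ldots,\tau_n$ and their faces to this fan yields a regular
fan. Every fan is contained in a complete fan \cite{Sumihiro}, and every fan
has a regular subdivision that retains all its regular cones
(\cite{CLS}, Theorem 11.1.9). We thus obtain a smooth complete toric variety
containing $P_s-\Gamma_s$. Blowing up the remaining $n^2-n$ points gives a
smooth complete variety $X_s$ that contains $P-\Gamma_s$ as an open subset,
and the $R_i(x^s)$ are local rings of points outside this open subset.

For $t\neq s$ the complete curve $\Gamma_t$ is closed in $X_s$. Let $X$ be
obtained by gluing the varieties $U_s=X_s-\bigcup_{t\neq s}\Gamma_t$
along their common open subset $P-\bigcup_t\Gamma_t$. This is a smooth
integral scheme of finite type. It contains the complement $V$ of all the
axes in $\PP^n$.

To see that $X$ is separated and complete, we have to show that each
valuation of $K$ over $k$ has exactly one center on $X$. Let $z$ be its
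center on $P$. Its center on $X_s$ lies in $P-\Gamma_s$ if and only if
$z\notin\Gamma_s$, and then it equals $z$. So if $z$ lies on no $\Gamma_s$,
it is the only center on $X$. If $z\in\Gamma_s$, the valuation has exactly
one center on $U_s$, and none on $U_t$ for $t\neq s$.
\qed

\section{Nonexistence of smooth coverings}

A \emph{covering} of a normal variety $U$ is a finite surjective morphism
$Y\ra U$ from a normal variety. In other words, $Y$ is the normalization of
$U$ in a finite extension $L$ of its function field. Let $p$ be the
characteristic exponent of $k$, so $p=1$ in characteristic zero. We speak of
a \emph{Frobenius covering} if $L=k(U)^{1/q}$ for some power $q\geq 1$ of $p$.
Then $Y$ is isomorphic to $U$ as an abstract scheme, and the covering becomes
the $q$-th power map. Which other coverings of the variety $X$ in Theorem
\ref{construction} have mild singularities?

Let us first say what we mean by mild. We use Mumford's intersection theory
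\cite{Mumford} on excellent normal 2-dimensional schemes, which is defined by
pulling back to a resolution of singularities \cite{Lipman}. If
$\mu:S'\ra S$ is a proper birational morphism of such schemes, each Weil
divisor $G$ on $S$ has a pullback $\mu^*G$. This is the unique $\QQ$-divisor
with direct image $G$ and degree zero on all exceptional curves. It is
effective if $G$ is. Now suppose $S$ is the spectrum of the local ring at a
point of codimension two on a normal variety. We call the point
\emph{log canonical} if $K_{S'}+F-\mu^*K_S$ is effective for all $\mu$,
where $F$ is the reduced exceptional divisor. This holds at smooth points,
and at all points of codimension two on varieties that are log canonical in
the usual sense.

\begin{theorem}
\mylabel{main}
Let $U\subset X$ be an open subset containing the marked points, for example
$U=X$. Let $Y\ra U$ be a covering such that $Y$ is log canonical at all points
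over the marked points. Then $Y\ra U$ is a Frobenius covering. In
characteristic zero, it is an isomorphism.
\end{theorem}

The plan is as follows. For each of our tori, the covering defines a convex
function on $\ZZ^n$. The hypothesis makes this function almost linear on the
cones $\tau_i$, and their cyclic position then makes it almost linear
everywhere. This means that a nontrivial covering must be heavily ramified
along coordinate hyperplanes. Only Frobenius can do so for all the tori at
once. We begin with a form of the adjunction inequality.

\begin{proposition}
\label{adjunction}
Let $S$ be a normal proper surface over an arbitrary field $\kappa$, let $D$ be
a reduced divisor, and let $E$ be a component of $D$ that meets $D'=D-E$ in at
least two closed points. Then $(K_S+D)\cdot E\geq 0$.
\end{proposition}

\proof
Since $S$ is Cohen--Macaulay, dualizing $0\ra\O_S(-D)\ra\O_S\ra\O_D\ra0$
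gives a surjection $\O_S(K_S+D)\ra\omega_D$ onto the dualizing sheaf, which is
torsion free on $D$. Dualizing
$$
0\ra\O_D\ra\O_E\oplus\O_{D'}\ra\O_{E\cap D'}\ra 0
$$
gives an inclusion $\omega_E\oplus\omega_{D'}\subset\omega_D$ that is strict
at each point $z\in E\cap D'$. The subsheaf $\omega_{D'}$ consists of the
sections that vanish generically on $E$. Therefore some germ of $\omega_D$ at
$z$ restricts to a rational section on $E$ that does not lie in $\omega_E$.
Let $\nu:\tilde E\ra E$ be the normalization. As
$\nu_*\omega_{\tilde E}\subset\omega_E$, this section has a pole at some
point over $z$. So the invertible sheaf $\shM$ on $\tilde E$ generated by
$\omega_D$ contains $\omega_{\tilde E}(z_1+z_2)$ for two different closed
points $z_1,z_2$. With $c=h^0(\O_{\tilde E})$ we have
$\deg\omega_{\tilde E}\geq -2c$ and $\deg z_i\geq c$. Hence $\deg\shM\geq0$.

Choose a resolution $\mu:S'\ra S$ on which the strict transform of $E$ is
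$\tilde E$, and set $G=\mu^*(K_S+D)$. Pullback preserves effectivity, so local
sections of $\O_S(K_S+D)$ give local sections of $\O_{S'}(\lfloor G\rfloor)$.
The sheaf $\shM$ is the pullback of $\O_S(K_S+D)$ to $\tilde E$ modulo
torsion, so it injects into $\O_{S'}(\lfloor G\rfloor)|_{\tilde E}$. Finally,
$G-\lfloor G\rfloor$ is effective and exceptional. Thus
$$
0\leq\deg\shM\leq\lfloor G\rfloor\cdot\tilde E\leq G\cdot\tilde E
=(K_S+D)\cdot E.
$$
\qed

\medskip
Now let $K\subset L$ be a finite extension of degree $d$, not necessarily
separable. Since $k$ is perfect, $\Omega^1_{L/k}$ has dimension $n$.
Fix a nonzero $\eta\in\Omega^n_{L/k}$. Its divisor is a canonical divisor on
each normal variety with function field $L$. If such a variety is proper over
a torus with function field $\kappa$, then $\Div(\eta)$ restricts to a
canonical divisor of the generic fiber over $\kappa$, because the torus has
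trivial dualizing sheaf. We always use these canonical divisors.

Let $v$ be the valuation of a prime divisor on a normal model of $K$. Write
$w|v$ for the normalized valuations of $L$ over $v$, with ramification
indices $e_w$ and residue degrees $f_w$. Then $\sum e_wf_w=d$. Set
$$
a(v)=\sum_{w|v}f_w\ord_w(\eta)\quad\text{and}\quad f(v)=\sum_{w|v}f_w.
$$
Fix a coordinate system $x$, with torus $T$. Since $T$ has trivial class group,
there is some $g\in K^\times$ with $v(g)=a(v)$ for all prime divisors of $T$.
For primitive $\rho\in\ZZ^n$ we define
\begin{equation}
\label{phi}
\varphi(\rho)=a(v_\rho)+f(v_\rho)-v_\rho(g),
\end{equation}
and extend this to $\ZZ^n$ by $\varphi(m\rho)=m\varphi(\rho)$ for $m\geq 0$.

The meaning of $\varphi$ is the following. Suppose $W$ is a toric variety for
$T$, or a localization of one, with boundary divisors $E_\rho$. Let
$\pi:S\ra W$ be its normalization in $L$, and $D$ the reduced preimage of the
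boundary. Then
\begin{equation}
\label{pushforward}
\pi_*(K_S+D)=\Div(g)+\sum\varphi(\rho)E_\rho.
\end{equation}

\begin{proposition}
\label{convex}
We have $\varphi(u+u')\leq\varphi(u)+\varphi(u')$ for all $u,u'\in\ZZ^n$.
\end{proposition}

\proof
Choose a direct summand $\Lambda\subset\ZZ^n$ of rank two containing $u$ and
$u'$, and a complete regular fan in $\Lambda\otimes\RR$ such that $u$, $u'$ and
$u+u'$ lie on rays. Let $\kappa\subset K$ be the field generated over $k$ by
the characters orthogonal to $\Lambda$. The fan defines a smooth proper toric
surface $W$ over $\kappa$ with function field $K$. Let $\pi:S\ra W$ and $D$
be as above.

Each component $E$ of $\pi^{-1}(E_\rho)$ surjects onto $E_\rho$, so it has
points over both torus fixed points of $E_\rho$. Through such a point
passes a component of the preimage of the adjacent boundary curve. So
Proposition \ref{adjunction} applies to $E$. Let $\rho_-$ and $\rho_+$ be the
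neighbors of $\rho$, and write $\rho_-+\rho_+=m\rho$, so that $E_\rho^2=-m$.
By (\ref{pushforward}) and the projection formula,
$$
\varphi(\rho_-)+\varphi(\rho_+)-m\varphi(\rho)=(K_S+D)\cdot\pi^*E_\rho\geq 0.
$$
Consequently, the function on $\Lambda\otimes\RR$ that is linear on each cone
and agrees with $\varphi$ on the rays is convex. Being positively homogeneous,
it is subadditive, and it agrees with $\varphi$ at $u$, $u'$ and $u+u'$.
\qed

\medskip
The hypothesis on singularities gives a bound in the other direction:

\begin{proposition}
\label{defect}
Suppose that the normalization $S$ of $W=\Spec R_i(x)$ in $L$ is log canonical
at its closed points. Then
$\varphi(\rho_i)+\varphi(\rho_i')-\varphi(\rho_i+\rho_i')\leq 2d$.
\end{proposition}

\proof
Let $y,y'$ be characters defining the two boundary divisors on $W$. They form
a regular system of parameters. Let $\sigma:\tilde W\ra W$ be the blowing-up
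of the closed point. Its exceptional curve $E$ has valuation
$v_{\rho_i+\rho_i'}$. Let $\tilde\pi:\tilde S\ra\tilde W$ be the normalization
in $L$, and $\mu:\tilde S\ra S$ the induced map. The reduced exceptional
divisor $F$ of $\mu$ is the reduced preimage of $E$. Let $D$ and $\tilde D$ be
the reduced divisors of $yy'$ on $S$ and $\tilde S$. Then
$$
G=K_{\tilde S}+\tilde D-\mu^*(K_S+D)
$$
is supported on $F$. Consider a component of $F$, with valuation $w$. Its
coefficient in $K_{\tilde S}+\tilde D-\mu^*K_S$ is nonnegative by assumption.
Its coefficient in $\mu^*D$ is at most $w(yy')=2e_w$, because
$D\leq\Div(yy')$. So the coefficient of $E$ in $\tilde\pi_*G$ is at least
$-2\sum e_wf_w=-2d$.

On the other hand, $\tilde\pi_*\mu^*(K_S+D)=\sigma^*\pi_*(K_S+D)$, since the
two sides agree outside $E$ and have degree zero on $E$. Applying
(\ref{pushforward}) to $W$ and $\tilde W$, we get
$$
\tilde\pi_*G=
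\bigl(\varphi(\rho_i+\rho_i')-\varphi(\rho_i)-\varphi(\rho_i')\bigr)E,
$$
and the assertion follows.
\qed

\medskip
Next we add these bounds around the cycle, as in \cite{Payne} and \cite{FP}.

\begin{proposition}
\label{width}
Suppose that the hypothesis of Proposition \ref{defect} holds for
$i=1,\ldots,n$. Then $\varphi(\eps_i)+\varphi(-\eps_i)<d/4$ for all $i$.
\end{proposition}

\proof
Set $\beta_i=\varphi(\eps_i)+\varphi(-\eps_i)$. These numbers are nonnegative
by Proposition \ref{convex}. Subtracting a linear function from $\varphi$
affects neither the $\beta_i$ nor the preceding two inequalities. So we may
assume $\varphi(\pm\eps_i)=\beta_i/2$. For $u\in\ZZ^n$, subadditivity gives
$$
|u_i|\beta_i-\sum_{l\neq i}|u_l|\beta_l\;\leq\; 2\varphi(u)
\;\leq\;\sum_l|u_l|\beta_l.
$$
Apply the lower bound to $\rho_i$ and $\rho_i'$, and the upper bound to their
sum, whose $i$-th entry is zero. Together with (\ref{vectors}) and Proposition
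\ref{defect}, this yields
$$
3N\beta_i-(2N+1)\beta_{i-1}-2\sum_{l\neq i-1,i}\beta_l\;\leq\; 2d.
$$
Summing over $i$, we obtain $(N-2n+3)\sum\beta_i\leq 2nd$. Since $N=10n$, this
gives $\sum\beta_i<d/4$.
\qed

\medskip
To interpret this bound, fix $i$ and write $K=\kappa(x_i)$, where
$\kappa=k(x_l\mid l\neq i)$. Let $C$ be the regular proper curve over $\kappa$
with function field $L$, and set $\gamma=\deg\omega_C$. The function $x_i$
defines a map $\psi:C\ra\PP^1_\kappa$ of degree $d$. For $t\in k\cup\{\infty\}$
let $v_t$ be the valuation of $K$ at the point $x_i=t$. Then
$v_0=v_{\eps_i}$ and $v_\infty=v_{-\eps_i}$. Taking degrees in
(\ref{pushforward}) for $W=\PP^1_\kappa$, we find
\begin{equation}
\label{degree}
\varphi(\eps_i)+\varphi(-\eps_i)=\gamma+f(v_0)+f(v_\infty).
\end{equation}
The map $\psi$ may be inseparable, so we need a substitute for the
Riemann--Hurwitz formula. It uses differentials over $k$ rather than over
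$\kappa$.

\begin{proposition}
\label{hurwitz}
Suppose that $dx_i\neq 0$ in $\Omega^1_{L/k}$, and that $\gamma<d$. Then
$\sum_{t\in A}(d-f(v_t))<3nd$ for every finite subset $A\subset k$.
\end{proposition}

\proof
The sheaf $\Omega=\Omega^1_{C/k}$ is locally free of rank $n$, because $C$ is
regular and $k$ is perfect. Its determinant is $\omega_C$. Let
$H=\psi^*(\infty)$, a divisor of degree $d$. Since $\gamma<d$, Serre duality
gives $H^1(C,\O_C(H))=0$. So each summand $\O(m)$ of the locally free sheaf
$\psi_*\O_C$ has $m\geq -2$. It follows that $H^0(C,\O_C(2H))$ spans $L$
over $K$.

Hence $\Omega^1_{L/k}$ is spanned by $dx_1,\ldots,dx_n$ and the differentials of
the elements of $H^0(C,\O_C(2H))$. Differentiation raises the order of a pole
by at most one. So all these differentials are global sections of $\Omega(3H)$,
and $dx_i$ is a global section of $\Omega(2H)$. Choose
$\theta_2,\ldots,\theta_n$ among them so that
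$\theta=dx_i\wedge\theta_2\wedge\ldots\wedge\theta_n$ is nonzero. Then $\theta$
is a global section of $\omega_C((3n-1)H)$. For $t\in A$ and $w|v_t$, the form
$dx_i=d(x_i-t)$ vanishes to order at least $e_w-1$ at $w$, and so does $\theta$.
Therefore
$$
\sum_{t\in A}(d-f(v_t))=\sum_{t\in A}\sum_{w|v_t}(e_w-1)f_w
\leq\gamma+(3n-1)d<3nd.
$$
\qed

\medskip
\emph{Proof of Theorem \ref{main}:}
Let $L$ be the function field of $Y$. We shall only use that the integral
closures of the marked rings in $L$ are log canonical. Suppose $p>1$ and
$K\subset L^p$. The $p$-th power map $L\ra L^p$ is an isomorphism of fields
that preserves $k$, and it carries the integral closure of a marked ring in
$L$ onto its integral closure in $L^p$. So the extension $K\subset L^p$, which
has smaller degree, satisfies the same hypothesis. Repeating this step, we may
assume that $p=1$ or $K\not\subset L^p$, and have to prove $L=K$.

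Under this assumption, the linear forms $z$ on $\AA^n$ with $dz=0$ in
$\Omega^1_{L/k}$ constitute a proper subspace. Indeed, for $p>1$ the kernel of
the differential is $L^p$. By property (i) in Section 1, this subspace
contains at most $n-1$ of the forms $z_{hi}$. So there is an index $h$ with
$dz_{hi}\neq 0$ for all $i$. Write $z_i=z_{hi}$.

Fix $i$. The field $\kappa_i=k(z_l\mid l\neq i)$, the curve $C$, the number
$\gamma$ and the valuation $v_\infty$ are the same for all $12n$ coordinate
systems $x^{hj}$. Let $v_j$ be the valuation at the point $z_i=z_i(o_{hj})$.
These points are pairwise different by property (ii). Proposition \ref{width}
and (\ref{degree}) give
\begin{equation}
\label{small}
\gamma+f(v_j)+f(v_\infty)<d/4\qquad\text{for } 1\leq j\leq 12n.
\end{equation}
In particular $\gamma<d$. Let $c$ be the degree of the field
$\kappa_i'=H^0(C,\O_C)$ over $\kappa_i$, so that
$d=c\,[L:\kappa_i'(z_i)]$. We claim that $L=\kappa_i'(z_i)$. If not, then
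$c\leq d/2$. Since $\gamma\geq -2c$ and $f(v_\infty)\geq c$, inequality
(\ref{small}) implies $f(v_j)<d/4+c\leq 3d/4$. But then
$$
\sum_{j=1}^{12n}(d-f(v_j))>12n\cdot d/4=3nd,
$$
which contradicts Proposition \ref{hurwitz}. This proves the claim.

We now know that $L=\kappa_i'(z_i)$ for every $i$. So each partial derivative
$\partial/\partial z_i$ extends from $K$ to $L$. Hence $dz_1,\ldots,dz_n$ is a
basis of $\Omega^1_{L/k}$, which means that $K\subset L$ is separable. Then
each $\kappa_i\subset\kappa_i'$ is separable as well, so $L$ is unramified over
all closed points of $\PP^1_{\kappa_i}$. Consider $(\PP^1)^n$ with coordinates
$z_1,\ldots,z_n$. Each of its prime divisors has positive degree on some factor,
hence is a closed point of some $\PP^1_{\kappa_i}$. By purity of the branch
locus, the normalization of $(\PP^1)^n$ in $L$ is \'etale over $(\PP^1)^n$. The
latter is simply connected, so $L=K$.
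\qed

\begin{remark}
In characteristic zero, take $\eta=d\log x_1\wedge\ldots\wedge d\log x_n$.
Then $g$ is an equation for the branch divisor on $T$, counted with
multiplicities, and $\varphi(\rho)=-v_\rho(g)$. The left side in Proposition
\ref{defect} is the multiplicity of the closure of this divisor at a marked
point, and $\beta_i$ is the width of the Newton polytope of $g$ in the $i$-th
direction. So the cones force the branch divisor to have multiplicities that
are large compared to its degree. This is why no Bertini argument can work
on $X$.
\end{remark}

\begin{remark}
In Theorem \ref{main}, one cannot replace log canonical by Cohen--Macaulay,
or even by Gorenstein. For $p\neq 2$, the normalization of $X$ in any quadratic
extension of $K$ is locally a hypersurface.
\end{remark}

\section{Applications to stacks and algebraic spaces}

We now return to the question in the introduction. As before, $X$ is the
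variety from Theorem \ref{construction}, and $V\subset X$ is the complement of
finitely many lines in $\PP^n$. It contains no marked point. Since $n\geq 3$,
a general projective translate of any curve in $\PP^n$ is contained in $V$.
The first application concerns the covering lemma of Bloch and Gieseker.

\begin{proposition}
\label{roots}
There is an invertible $\O_X$-module $\shL$ with the following property. If
$\pi:Y\ra X$ is a covering with $Y$ smooth, and $m\geq 2$ is prime to $p$, then
$\pi^*\shL$ is not an $m$-th power in $\Pic(Y)$.
\end{proposition}

\proof
Let $\shL$ be an extension of $\O_{\PP^n}(1)|_V$ to $X$. By Theorem \ref{main},
there is an isomorphism of schemes $Y\simeq X$ that identifies $\pi^*\shL$ with
$\shL^{\otimes q}$ for some power $q$ of $p$. This sheaf has degree $q$ on a
line contained in $V$, and $m$ does not divide $q$.
\qed

\medskip
Next fix a prime $\ell\neq p$. Let $X'\ra X$ be the weighted blowing-up of a
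closed point of $V$, with weights $(1,\ldots,1,\ell)$. The complete variety $X'$
has exactly one singular point, a quotient singularity of type
$\frac{1}{\ell}(1,\ldots,1,-1)$.

\begin{proposition}
\label{singular}
There is no covering $Y\ra X'$ with $Y$ smooth.
\end{proposition}

\proof
Suppose there is one. The varieties $X$ and $X'$ share an open subset that
contains the marked points. By Theorem \ref{main}, the function field of $Y$ is
$K^{1/q}$. So $Y$ is a Frobenius covering of $X'$. As a scheme it is then
isomorphic to $X'$, which is not regular.
\qed

\medskip
The same reasoning applies to Hironaka's algebraic spaces
(\cite{Hartshorne}, Appendix B, Example 3.4.2), whose construction we recall.
Choose a nodal plane cubic contained in $V$. Away from the node, blow up the
cubic. On an \'etale neighborhood of the node on which the two branches are
separate components, first blow up one branch, and then the strict transform
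of the other. These modifications glue to a smooth proper algebraic space
$X''\ra X$.

\begin{proposition}
\label{space}
There is no finite surjective morphism $Y\ra X''$ from a smooth variety.
\end{proposition}

\proof
As in the preceding proof, $Y$ would be the normalization of $X''$ in some
$K^{1/q}$, hence abstractly isomorphic to $X''$. So it is enough to see that
$X''$ is not a scheme. The fiber of the first blowing-up over the node is
$\PP^{n-2}$, and the second center meets it in one point. Let $B\subset X''$
be the strict transform of a line through this point. It has degree $-1$ on
the first branch of the exceptional divisor and degree $1$ on the second. The
exceptional divisor is irreducible, and together with $\Pic(X)$ it generates
$\Pic(X'')$. So $B$ is numerically trivial. This cannot happen on a smooth
complete variety, where any irreducible curve meets some effective divisor in a
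finite nonempty set.
\qed

\medskip
Recall from \cite{EHKV} that a \emph{quotient stack} is the quotient of an
algebraic space by a linear algebraic group. Apart from quasiprojectivity, the
following stacks satisfy all hypotheses of the theorem of Kresch and Vistoli.

\begin{theorem}
\label{stacks}
For each $n\geq 3$ there are smooth proper tame Deligne--Mumford quotient stacks
$\stX$ of dimension $n$ that receive no finite surjective morphism from a smooth
scheme. One can take $\stX$ to be of each of the following types:
\begin{enumerate}
\item a $\mu_\ell$-gerbe over a smooth complete variety;
\item a stack with exactly one point with nontrivial stabilizer, whose coarse
moduli space is a variety;
\item an algebraic space.
\end{enumerate}
\end{theorem}

\proof
Our stacks are irreducible, so it suffices to exclude morphisms $Y\ra\stX$
with $Y$ connected. The composition of such a morphism with the map to the
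coarse moduli space is proper and quasifinite, hence finite.

For (i), take the gerbe of $\ell$-th roots of the sheaf $\shL$ in Proposition
\ref{roots}. It is the quotient of the $\GG_m$-torsor of $\shL$ by $\GG_m$,
acting through its $\ell$-th power. A morphism $Y\ra\stX$ provides an $\ell$-th
root of the pullback of $\shL$, so Proposition \ref{roots} applies.

For (ii), take the stack-theoretic weighted blowing-up with weights
$(1,\ldots,1,\ell)$, that is, the quotient by $\GG_m$ of the complement of the
zero section in the spectrum of the weighted Rees algebra. This stack is smooth,
its coarse moduli space is $X'$, and its only nontrivial stabilizer is
$\mu_\ell$, over the singular point. Now use Proposition \ref{singular}.

For (iii), take $X''$ and use Proposition \ref{space}.
\qed

\begin{remark}
\label{surfaces}
There are no such examples with $n\leq 2$. The coarse moduli space of a smooth
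proper tame Deligne--Mumford stack of dimension two is a proper normal surface
with rational singularities, hence projective (\cite{Artin}, Theorem 2.3). So
\cite{KV}, Theorem 2.1 provides a smooth covering for every such quotient stack,
and likewise in dimension at most one.
\end{remark}

\begin{remark}
Proposition \ref{singular} puts no condition on the Galois group. As a special
case, $X'$ is not the quotient of a smooth variety by a finite group. This bears
on the nonprojective case of a question of Fulton, for which we refer to
Geraschenko and Satriano \cite{GS}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Artin}
M.~Artin: Some numerical criteria for contractability of curves on algebraic
surfaces. Amer.\ J.\ Math.\ 84 (1962), 485--496.

\bibitem{BG}
S.~Bloch, D.~Gieseker: The positivity of the Chern classes of an ample vector
bundle. Invent.\ Math.\ 12 (1971), 112--117.

\bibitem{CLS}
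D.~Cox, J.~Little, H.~Schenck: Toric varieties. Grad.\ Stud.\ Math.\ 124.
Amer.\ Math.\ Soc., Providence, 2011.

\bibitem{EHKV}
D.~Edidin, B.~Hassett, A.~Kresch, A.~Vistoli: Brauer groups and quotient stacks.
Amer.\ J.\ Math.\ 123 (2001), 761--777.

\bibitem{FP}
O.~Fujino, S.~Payne: Smooth complete toric threefolds with no nontrivial nef line
bundles. Proc.\ Japan Acad.\ Ser.\ A 81 (2005), 174--179.

\bibitem{GS}
A.~Geraschenko, M.~Satriano: Torus quotients as global quotients by finite
groups. J.\ London Math.\ Soc.\ 92 (2015), 736--759.

\bibitem{Hartshorne}
R.~Hartshorne: Algebraic geometry. Grad.\ Texts in Math.\ 52. Springer,
New York, 1977.

\bibitem{Kawamata}
Y.~Kawamata: Characterization of abelian varieties. Compositio Math.\ 43 (1981),
253--276.

\bibitem{KV}
A.~Kresch, A.~Vistoli: On coverings of Deligne--Mumford stacks and surjectivity
of the Brauer map. Bull.\ London Math.\ Soc.\ 36 (2004), 188--192.

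\bibitem{Lipman}
J.~Lipman: Desingularization of two-dimensional schemes. Ann.\ of Math.\ 107
(1978), 151--207.

\bibitem{Mumford}
D.~Mumford: The topology of normal singularities of an algebraic surface and a
criterion for simplicity. Publ.\ Math.\ IH\'ES 9 (1961), 5--22.

\bibitem{Payne}
S.~Payne: A smooth, complete threefold with no nontrivial nef line bundles.
Preprint, arXiv:math/0501204.

\bibitem{Sumihiro}
H.~Sumihiro: Equivariant completion. J.\ Math.\ Kyoto Univ.\ 14 (1974), 1--28.

\end{thebibliography}

\end{document}
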